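\documentclass[a4paper,12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\wt}{\widetilde}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

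\title{\large\textbf{LOOP SOUPS IN THREE AND FOUR DIMENSIONS ARE\\ STRICTLY SUBCRITICAL AT INTENSITY ONE HALF}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical intensity for percolation of the random walk loop soup on $\Z^3$ and $\Z^4$ is strictly larger than $1/2$, its value on the cable system. This answers a question of Cai and Ding in the two dimensions left open by Betz, Drewitz, Klippel and M\"onch. The result follows from a comparison which holds on a large class of graphs with regular volume growth and polynomially decaying Green function: slightly above intensity $1/2$, any two sets are at most as likely to be connected by discrete loops as by cable loops at intensity $1/2$. As a consequence, the critical intensity of the Brownian loop soup in $\R^3$ is also strictly larger than $1/2$.
\end{abstract}

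{\small\tableofcontents}

\section{Introduction}

This article locates the intensity $1/2$, at which Poisson ensembles of Markov loops are tied to the Gaussian free field, in the phase diagram of loop percolation. On the cable system of $\Z^d$, $d\ge3$, this intensity is exactly critical. The discrete loop soup is obtained by discarding connections made inside single edges, whereas raising the intensity adds loops of all sizes. The issue is whether a microscopic loss can outweigh a gain which is present at every scale. Informally, our first result says that it does:
\begin{equation}\label{informal}
\begin{split}
&\text{the connections made inside the cables are worth more than}\\
&\text{a small, fixed increase in the intensity of loops of all sizes.}
\end{split}
\end{equation}

To be precise, let $(G,\lambda)$ be an infinite weighted graph, whose random walk has transition probabilities $p_{x,y}$ and Green function $g$. A loop is a nearest-neighbor path $\gamma=(x_0,\dots,x_n)$ with $n\ge2$ and $x_n=x_0$. Its mass is
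\begin{equation}\label{mu}
\mu(\gamma)=\frac{p(\gamma)}{n},\qquad\text{where }p(\gamma)=\prod_{i<n}p_{x_i,x_{i+1}}.
\end{equation}
The \emph{random walk loop soup} at intensity $\alpha>0$, see \cite{LTF,LeJ}, is the Poisson process with intensity measure $\alpha\mu$. We denote its law by $\P_\alpha$. Its clusters are the components of the graph formed by the edges which its loops cross, and
\[
\alpha_c(G)=\sup\{\alpha>0;\ \P_\alpha\text{-a.s., all clusters are finite}\}.
\]
This percolation problem was introduced in \cite{LL}, and $0<\alpha_c(\Z^d)<\infty$ for $d\ge3$ by \cite{LL,CS}.

Replacing the edges by intervals yields the cable system $\wt G$. It carries a soup of Brownian loops, with law $\wt\P_\alpha$, whose clusters contain the discrete ones. Lupu \cite{Lu} identified the clusters under $\wt\P_{1/2}$ with the sign clusters of the free field on $\wt G$, and deduced that $\alpha_c(\Z^d)\ge1/2$. Chang, Du and Li \cite{CDL} showed that the threshold on the cable system of $\Z^d$ equals $1/2$. The two thresholds need not differ: on the half-plane with killing at the boundary, both are equal to $1/2$, see \cite{Lu2}.

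In high dimensions they do differ, since $\alpha_c(\Z^d)\to\infty$ as $d\to\infty$, see \cite{CS}. Cai and Ding \cite[end of Section 1]{CDgap} asked what happens in low dimensions. The best result so far is due to Betz, Drewitz, Klippel and M\"onch \cite{BDKM}, who proved that $\alpha_c>1/2$ on regular trees and on $\Z^d$ for $d\ge5$. On $\Z^d$, they dominate a cluster by a branching process whose mean is the expected number of vertices sharing a loop with the origin. This mean is infinite for every $\alpha>0$ when $d=3,4$, and these two cases are stated as open in \cite{BDKM} and \cite{Gao}.

We work on the graphs studied by Drewitz, Pr\'evost and Rodriguez in \cite{DPR}. Transition probabilities along edges are bounded below, balls of radius $L$ have volume of order $L^D$, and $g$ decays like the distance to the power $-\nu$, for some $\nu>0$. These conditions are labeled \eqref{p0}, \eqref{V} and \eqref{G} in Section~\ref{S:setup}. By \cite[Corollary 3.9]{DPR}, they hold for $\Z^d$, $d\ge3$ (with $\nu=d-2$), for Cayley graphs of polynomial growth of degree at least three, for Sierpinski carpets in dimension at least three, and for the product of the Sierpinski gasket with $\Z$. Below, $S_1\lr S_2$ means that some cluster meets both $S_1$ and $S_2$.

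\begin{The}\label{T:main}
If \eqref{p0}, \eqref{V} and \eqref{G} hold, there exists $\eps>0$ such that
\begin{equation}\label{main}
\P_{\frac12+\eps}(S_1\lr S_2)\le\wt\P_{\frac12}(S_1\lr S_2)\qquad\text{for all }S_1,S_2\subset G,
\end{equation}
and $\alpha_c(G)\ge\frac12+\eps$. In particular, $\alpha_c(\Z^3)>\frac12$ and $\alpha_c(\Z^4)>\frac12$.
\end{The}

Thus every upper bound on a connection probability for the critical cable model also applies to the discrete soup slightly above $1/2$. For example, $\P_{1/2+\eps}(x\lr y)\le Cg(x,y)$.

Since \eqref{main} is uniform in the two sets, it has consequences in the continuum. The \emph{Brownian loop soup} in $\R^3$ at intensity $\alpha$, cf.\ \cite{LW}, is the Poisson process with intensity measure
\begin{equation}\label{BLS}
\alpha\int_{\R^3}\mathrm dx\int_0^\infty\frac{\mathrm dt}{t}\,(2\pi t)^{-3/2}\,P^t_{x,x},
\end{equation}
where $P^t_{x,x}$ is the law of the Brownian bridge of duration $t$ from $x$ to $x$. We write $\P^{B}_\alpha$ for its law. Two loops lie in the same cluster if they are linked by a finite chain of intersecting loops. Jego and Lupu \cite{JL} proved that unbounded clusters appear at a threshold $\alpha_c(\R^3)\in(0,\infty)$, and Gao \cite{Gao} showed that several natural definitions of this threshold agree. One knows from \cite{CDgap} that $\alpha_c(\R^3)\ge1/2$. Whether equality holds is asked there, see also \cite[Section 1.1]{Gao}.

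\begin{The}\label{T:BLS}
There exist $\eps>0$ and $C<\infty$ such that, for all $0<r<R$,
\begin{equation}\label{mainBLS}
\P^{B}_{\frac12+\eps}\big(\{|x|<r\}\lr\{|x|>R\}\big)\le C(r/R)^{1/2}.
\end{equation}
In particular, $\alpha_c(\R^3)>\frac12$.
\end{The}

Let us outline the proof of Theorem~\ref{T:main}. It shares the idea of paying locally for a long-range perturbation with the mechanism by which \cite{DPR18,DPR} show that the discrete sign clusters of the free field are supercritical. There, an isomorphism theorem exchanges a Poisson cloud of random walk trajectories at intensity $u$ for a shift of the field by $\sqrt{2u}$. The shift is then paid for one vertex at a time, out of the difference between connections on $G$ and on $\wt G$. A long-range perturbation of size $u$ thus costs a local perturbation of size $\sqrt u$. Now, seen from a ball of radius $L$, the loops with diameter of order $L$ resemble such a cloud with $u\approx L^{-\nu}$. This suggests that they have a local cost of order $L^{-\nu/2}$, which is summable along a geometric sequence of scales $L_k$.

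We express this cost as an inequality between derivatives, in the manner of Aizenman and Grimmett \cite{AG}. Give each scale its own intensity, and let $I_k$ be the derivative of the probability of $S_1\lr S_2$ in the intensity at scale $L_k$. Here $k=0$ refers to loops visiting two or three vertices. For suitable intensities, we prove that
\begin{equation}\label{introkey}
I_k\le CL_k^{-\nu/2}I_0+\tfrac12I_{k+3}.
\end{equation}
A local surgery around a large pivotal loop would cost a factor growing with $L_k$. The decay in \eqref{introkey} comes instead from the free field, through Lemma~\ref{L:shift}. It forces two distinct clusters which both have large capacity in a ball of radius $L$ to come within distance two of each other at many places, at least of order $L^{\nu/2}$ on average. For $\Z^d$ with $d\le5$, this exponent is the dimension of the cut edges of critical cable clusters found in \cite{CDcut}. We do not use that result, since we need a bound for arbitrary $S_1,S_2$ and for perturbed intensities.

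The perturbation is the main obstacle, because the isomorphism is lost as soon as some small loops are removed. We restore them inside a ball, off the cluster of $S_1$, and estimate the resulting error. Most of it can be absorbed. The rest lives at a larger scale, and produces the last term in \eqref{introkey}. We then raise the intensities one scale at a time, from large scales to small ones, and pay for that term by giving back half of an earlier increase. Trading the scales of a model one by one against local noise follows an idea of \cite{DGRSY}, see also \cite{DGRS}.

The article is organized as follows. Section~\ref{S:setup} contains the assumptions and the known facts we use. Section~\ref{S:paths} compares masses of paths and loops with capacities. Section~\ref{S:contacts} proves the central estimate, Proposition~\ref{P:contacts}. Section~\ref{S:interp} deduces \eqref{introkey} and carries out the interpolation. Both theorems are proved in Section~\ref{S:end}, apart from a random walk estimate which is shown in the appendix.

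Throughout, $c$ and $C$ are positive and finite constants whose values may change between occurrences, while numbered constants keep their value. Unless indicated otherwise, they depend only on the parameters in \eqref{p0}, \eqref{V} and \eqref{G}. They never depend on $S_1$, $S_2$, the scale or the intensities.

\section{Framework and basic facts}\label{S:setup}

Let $G$ be an infinite, connected, locally finite graph with graph distance $d_G$ and symmetric weights $\lambda_{x,y}$, which are positive exactly when $x\sim y$. Set $\lambda_x=\sum_y\lambda_{x,y}$ and $p_{x,y}=\lambda_{x,y}/\lambda_x$, and let $Z$ be the corresponding random walk, started at $x$ under $P_x$. We write $H_K$ for its entrance time in $K$, $\wt H_K$ for its first positive time in $K$, and $T_U$ for its exit time from $U$. Let
\[
g_U(x,y)=\lambda_y^{-1}E_x\Big[\sum_{n<T_U}1_{\{Z_n=y\}}\Big],\qquad g=g_G.
\]
For finite $K$, let $e_K(x)=\lambda_xP_x(\wt H_K=\infty)1_K(x)$ and $\capa(K)=\sum_xe_K(x)$. Recall that $\sum_yg(x,y)e_K(y)=P_x(H_K<\infty)$, and that the capacity is increasing and subadditive.

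The graph is endowed with a distance $\dd$, to which diameters and closed balls $B(x,L)$ refer. We assume from now on that, for some $0<\nu\le D-2$,
\begin{align}
&p_{x,y}\ge c\quad\text{for all }x\sim y,\tag{$p_0$}\label{p0}\\
&cL^D\le\textstyle\sum_{y\in B(x,L)}\lambda_y\le CL^D\quad\text{for all }x\in G,\ L\ge1,\tag{$V_D$}\label{V}\\
&c\le g(x,x)\le C,\quad c\,\dd(x,y)^{-\nu}\le g(x,y)\le C\dd(x,y)^{-\nu}\quad\text{for all }x\ne y.\tag{$G_\nu$}\label{G}
\end{align}
Degrees are then bounded. By \cite[Lemma 2.3]{DPR}, $c\le\lambda_{x,y}\le\lambda_x\le C$ for $x\sim y$, and $\dd\le Cd_G$. We rescale $\dd$ so that $\dd\le d_G$. By \cite[(3.11)]{DPR},
\begin{equation}\label{capball}
cr^\nu\le\capa(B(x,r))\le Cr^\nu\qquad\text{for }r\ge1.
\end{equation}
By \cite[Lemma 3.1, (3.3) and (3.8)]{DPR} and \eqref{capball}, we can fix a constant $M\ge32$ such that, for all $x\in G$ and $r\ge1$,
\begin{align}
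&P_y(H_K<T_{B(x,Mr)})\ge c_1r^{-\nu}\capa(K)\quad\text{for }y\in B(x,2r),\ K\subset B(x,2r),\label{hit}\\
&P_y(H_{B(x,3r)}<\infty)\le\tfrac12\quad\text{for }y\notin B(x,Mr),\label{escape}\\
&f(y)\ge cf(x)\quad\text{for }y\in B(x,r)\text{ and }f\ge0\text{ harmonic in }B(x,Mr).\label{harnack}
\end{align}

The cable system $\wt G$ is obtained by replacing each edge $\{x,y\}$ by an interval, or \emph{cable}, of length $1/(2\lambda_{x,y})$. We will use the following elementary observation:
\begin{equation}\label{obs}
\begin{split}
&\text{if two connected subsets of $\wt G$ intersect and each contains a vertex,}\\
&\text{then some vertex of one is within graph distance $1$ of a vertex of the other.}
\end{split}
\end{equation}
A \emph{domain} is a bounded open set $O\subset\wt G$ with finite boundary. We write $\wt g_O$ for the Green function of Brownian motion on $\wt G$ killed on leaving $O$, extended by zero. For finite $U\subset G$, let $\wt U$ be the union of $U$ and the open cables having an endpoint in $U$. If $K\subset G$, then $\wt g_{\wt U\setminus K}$ agrees with $g_{U\setminus K}$ on vertices.

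Let $\wt\mu$ be the Brownian loop measure on $\wt G$; we refer to \cite[Section 2]{Lu} for the facts which follow. A given point is $\wt\mu$-a.e.\ not on the boundary of the range of a loop, and the loops covering it which visit at most one vertex have infinite mass, also within any neighborhood of the point. When speaking of unions and intersections, \emph{we identify a cable loop with the interior of its range}, which is open and connected. The \emph{clusters} of a collection of loops are the connected components of their union, so two loops are in the same cluster if and only if a finite chain of intersecting loops links them. A loop is \emph{fundamental} if it visits at least two vertices. Recording the successive vertices visited maps $\wt\mu$, restricted to fundamental loops, to $\mu$, up to the choice of root.

The Poisson process with intensity $\alpha\wt\mu$ has law $\wt\P_\alpha$. For $\alpha=1/2$, we call its restriction to loops contained in a domain $O$ the \emph{critical soup in $O$}. Lupu's isomorphism \cite[Proposition 2.1]{Lu} states that
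\begin{equation}\label{iso}
\begin{split}
&\text{the clusters of the critical soup in $O$ are the components of $\{\ell>0\}$, where}\\
&\text{$\ell$ is its occupation field, and multiplying $\sqrt{2\ell}$ by an independent uniform sign}\\
&\text{on each cluster yields a centered Gaussian field $\varphi$ with covariance $\wt g_O$.}
\end{split}
\end{equation}
Computing $\E[\operatorname{sign}(\varphi_y\varphi_z)]$, one obtains for this soup that
\begin{equation}\label{arcsin}
\P(y\lr z)=\frac2\pi\arcsin\frac{\wt g_O(y,z)}{\sqrt{\wt g_O(y,y)\,\wt g_O(z,z)}},\qquad y,z\in O.
\end{equation}
The isomorphism also holds on all of $\wt G$. There, sign clusters have finite capacity by \cite[Theorem 1.1]{DPR22}, while infinite connected sets have infinite capacity by \cite[Lemma 3.2]{DPR}. Hence
\begin{equation}\label{bounded}
\wt\P_{1/2}\text{-a.s., all clusters are bounded.}
\end{equation}

Finally, we recall the spatial Markov property. Consider a Poisson process of cable loops, possibly with marks, and let $\cC$ be the union of the clusters meeting a given countable set. Revealing these clusters one generation of loops at a time shows that
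\begin{equation}\label{markov}
\begin{split}
&\text{given the loops in $\cC$, the other loops form a Poisson process whose}\\
&\text{intensity is the original one, restricted to loops disjoint from $\cC$.}
\end{split}
\end{equation}

\section{Paths, loops and capacities}\label{S:paths}

In this section, we compare the mass of loops visiting two given sets with a sum of products of capacities. Define the scales
\[
L_k=(2M^2)^k,\qquad k\ge1.
\]
Let $\Gamma_0$ be the set of discrete loops which visit at most three vertices. Any other loop belongs to $\Gamma_k$, where $k\ge1$ is minimal such that its diameter is at most $L_k$. Fundamental cable loops are classified according to their discrete trace.

A path $\pi=(x_0,\dots,x_n)$, $n\ge0$, has weight $w(\pi)=p(\pi)/\lambda_{x_n}$, with $p(\pi)$ as in \eqref{mu}. This weight is invariant under reversal, and $g_U(x,y)$ is the total weight of the paths from $x$ to $y$ in $U$. For $A_1,A_2\subset G$, let $A_i^+=\{x;\,d_G(x,A_i)\le4\}$. We denote by $\cW_k$ the total weight of the paths from $A_1^+$ to $A_2^+$ which have diameter at most $2ML_k$ and satisfy $x_j\notin A_1\cup A_2$ for $0<j<n$. We also set
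\begin{equation}\label{defE}
\cE(r)=r^{-D-\nu}\sum_{x\in G}\capa\big(A_1\cap B(x,r)\big)\capa\big(A_2\cap B(x,r)\big),\qquad\cE_k=\cE(L_k).
\end{equation}

\begin{Prop}\label{P:det}
For all $A_1,A_2\subset G$ and $k\ge1$,
\begin{align}
\cW_k&\le C\sum_{j=1}^{k+1}\cE_j,\label{det1}\\
\mu(\gamma\in\Gamma_k;\ \gamma\text{ visits }A_1^+\text{ and }A_2^+)&\le CL_k^{-\nu}\cW_k,\label{det2}\\
\mu(\gamma\in\Gamma_{k+1};\ \gamma\text{ visits }A_1\text{ and }A_2)&\ge cL_k^{-\nu}\cE_k.\label{det3}
\end{align}
\end{Prop}

The proof uses two simple facts. First, a path ending in $y$ with diameter at least $s$ visits a vertex at distance at least $s/2$ from $y$. By the Markov property at the first such visit and \eqref{G},
\begin{equation}\label{long}
\sum_{\pi:x\to y,\ \diam\pi\ge s}w(\pi)\le Cs^{-\nu}\qquad\text{for all }x,y\in G,\ s>0.
\end{equation}
Second, let $\mathcal R$ be a set of rooted loops, and let $m(\gamma)$ count how many of the $n$ cyclic shifts of a loop $\gamma$ of length $n$ belong to $\mathcal R$. Then \eqref{mu} gives
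\begin{equation}\label{reroot}
\int m\,\mathrm d\mu=\sum_{\gamma\in\mathcal R}p(\gamma).
\end{equation}

\begin{proof}[Proof of \eqref{det1}]
If a path counted in $\cW_k$ starts in $x$ and has diameter at most $32M$, then both $A_1$ and $A_2$ meet $B(x,L_1)$. For each $x$ these paths have total weight at most $C$, and non-empty sets have capacity at least $c$. They therefore contribute at most $C\cE_1$.

Now let $r\in\{4,8,16,\dots\}$ and $s=Mr$, and consider a path counted in $\cW_k$, from $x$ to $y$, with diameter in $(8s,16s]$. Cut it at its first exit from $B(x,s)$ and at its last visit outside $B(y,s)$. The initial and final pieces have diameter at most $3s$. Hence they are separated by a middle piece with diameter at least $2s$. Reversing the final piece and applying \eqref{long} to the middle one, we find that these paths have total weight at most
\begin{equation}\label{qq}
Cs^{-\nu}q_1(x)q_2(y),\qquad\text{where }q_i(x)=P_x\big(\wt H_{A_i}>T_{B(x,s)}\big).
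\end{equation}
We claim that for all $z\in G$,
\begin{equation}\label{sumq}
\sum_{x\in A_i^+\cap B(z,r)}q_i(x)\le C\capa(K),\qquad\text{where }K=A_i\cap B(z,2r).
\end{equation}
Indeed, for $x$ as in the sum, $K\subset B(x,3r)$, and so $q_i(x)\le2P_x(\wt H_K=\infty)$ by \eqref{escape}. Let $x'$ be a point of $K$ closest to $x$ for $d_G$. Since $r\ge4$, we have $d_G(x,x')\le4$. Forcing the walk along a geodesic from $x'$ to $x$ gives $e_K(x')\ge cP_x(\wt H_K=\infty)$. Each $x'$ arises from boundedly many $x$, and \eqref{sumq} follows.

By \eqref{V}, a pair $x,y$ with $\dd(x,y)\le16s$ lies in $B(z,17s)$ for at least $cs^D$ vertices $z$. Moreover, $B(z,17s)$ is covered by at most $C$ balls of radius $r$ centered in it. Summing \eqref{qq} with the help of \eqref{sumq}, the paths with diameter in $(8s,16s]$ thus contribute at most $C\cE(32s)$. Only values with $8s<2ML_k$ occur, and for these $32s\le L_{k+1}$. If $j\ge1$ is minimal with $32s\le L_j$, then $\cE(32s)\le C\cE_j$, and each $j$ arises from boundedly many $s$. This proves \eqref{det1}.
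\end{proof}

\begin{proof}[Proof of \eqref{det2}]
Cut $\gamma$ into two arcs at a visit to $A_1^+$ and a visit to $A_2^+$; one arc may have length zero. One of the two has diameter at least $\frac12\diam\gamma$. In the other, choose a shortest sub-arc $\pi$ with one end in $A_1^+$ and the other in $A_2^+$. Then $\pi$ or its reversal is counted in $\cW_k$. Some cyclic shift of $\gamma$ is the concatenation of $\pi$ with a path $\pi'$, and $\diam\pi'\ge L_{k-1}/2$ if $k\ge2$. If $x$ and $y$ are the ends of $\pi$, then $p(\gamma)=\lambda_x\lambda_yw(\pi)w(\pi')$. The sum over $\pi'$ is at most $CL_k^{-\nu}$, by \eqref{long} when $k\ge2$ and because $g\le C$ when $k=1$. The claim follows from \eqref{reroot}.
\end{proof}

\begin{proof}[Proof of \eqref{det3}]
Fix $x\in G$ and let $r=L_k$, $Q=B(x,r)$, $Q'=B(x,Mr)$ and $K_i=A_i\cap Q$. Let $\partial Q'$ be the outer vertex boundary of $Q'$, and $h(y)=P_x(Z_{T_{Q'}}=y)$. An \emph{$i$-tour} is a path which starts in $\partial Q'$, enters $Q$ before leaving $B(x,M^2r)$, then visits $K_i$ before leaving $Q'$, and stops on leaving $Q'$. We apply \eqref{hit} at radius $Mr$ together with \eqref{capball}, then \eqref{hit} at radius $r$, and then \eqref{harnack}. This shows that, for $y,y'\in\partial Q'$, the sum of $p(\pi)$ over the $i$-tours from $y$ to $y'$ is at least $cr^{-\nu}\capa(K_i)h(y')$.

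Let $\mathcal R$ be the set of loops consisting of a $1$-tour followed by a $2$-tour. Such a loop determines its two tours. It has $m(\gamma)\le2$, since there are only two times per period at which it leaves $Q'$ for the first time after a visit to $Q$. Its diameter lies in $(L_k,L_{k+1}]$, so it belongs to $\Gamma_{k+1}$. Since $h$ sums to one, \eqref{reroot} yields
\[
\mu(\gamma\in\Gamma_{k+1};\ \gamma\text{ visits }K_1\text{ and }K_2)\ge cr^{-2\nu}\capa(K_1)\capa(K_2).
\]
We conclude by summing over $x$, as a loop in $\Gamma_{k+1}$ meets $B(x,r)$ for at most $Cr^D$ vertices~$x$.
\end{proof}

\section{Isomorphism and contacts between clusters}\label{S:contacts}

We now let the intensity depend on the scale. For a \emph{profile} $\ba=(a_k)_{k\ge0}$ with values in $[0,1]$, let $\Q_\ba$ be the law of the Poisson process of cable loops with intensity $a_k\wt\mu$ on $\Gamma_k$, $k\ge0$, and $\frac12\wt\mu$ on non-fundamental loops. The expectation is denoted by $\E_\ba$. The constant profile $1/2$ gives $\wt\P_{1/2}$.

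In this section and the next, $S_1$ and $S_2$ are disjoint non-empty subsets of $G$, and $G\setminus S_2$ is finite. Let $\cC_i$ be the union of the clusters meeting $S_i$, let $A_i=\cC_i\cap G$, and let $\cN$ be the complement of $\{S_1\lr S_2\}$. The quantities $\cE_k$ and $\cW_k$ refer to these random sets $A_1,A_2$. Define
\[
I_k=\E_\ba\big[1_\cN\,\wt\mu(\gamma\in\Gamma_k;\ \gamma\text{ meets }\cC_1\text{ and }\cC_2)\big],\qquad\overline\cE_k=\E_\ba[1_\cN\,\cE_k].
\]
Both are finite, since $A_1\subset G\setminus S_2$ on $\cN$. The aim of this section is the following estimate.

\begin{Prop}\label{P:contacts}
Let $k\ge1$. If $a_0=\frac12-\delta$ with $\delta\in[0,\frac12]$, and $a_j\ge\frac12$ for $1\le j\le k+1$, then
\begin{equation}\label{contacts}
\overline\cE_k\le CL_k^{\nu/2}\Big(I_0+\delta\sum_{j=1}^{k+1}\overline\cE_j\Big).
\end{equation}
\end{Prop}

The proof comes after three lemmas. The first resembles the correspondence between intensity $u$ and height $\sqrt{2u}$. It is a variant of the computations of cluster capacities in \cite{DPR22}, see also \cite{LuW,DW}. For $\rho:G\to[0,\infty)$ and $A\subset\wt G$, write $\rho(A)=\sum_{x\in A\cap G}\rho(x)$ and $\wt g_O[\rho]=\sum_{x,y\in G}\rho(x)\rho(y)\wt g_O(x,y)$. We define $g_U[\rho]$ in the same way.

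\begin{Lem}\label{L:shift}
Let $O$ be a domain, $z\in O$, and let $\cD$ be the cluster of $z$ for the critical soup in $O$. Let $\rho:G\to[0,\infty)$ and $\Delta=\wt g_O[\rho]-\wt g_{O\setminus\overline\cD}[\rho]$. Then, for all $u>0$,
\[
\E\big[1-e^{-u\Delta}\big]\le C\sqrt u\;\E[\rho(\cD)].
\]
\end{Lem}

The left-hand side is the probability that $\cD$ is hit by an independent Poisson cloud of paths at intensity $u$, whose two ends are weighted by $\rho$.

\begin{proof}
Let $\varphi$ be as in \eqref{iso}. Set $X=\sum_{x\in O\cap G}\rho(x)\varphi_x$, $v=\wt g_O[\rho]$, $\sigma=\operatorname{sign}\varphi_z$ and $h=\sqrt{2u}$. Condition on $\sigma$ and on the loops in $\cD$. By \eqref{markov} and \eqref{iso}, the field on $O\setminus\overline\cD$ is then centered Gaussian with covariance $\wt g_{O\setminus\overline\cD}$. Since $\sigma\varphi\ge0$ on $\overline\cD$,
\[
\E[e^{-h\sigma X}]\le\E[e^{u(v-\Delta)}].
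\]
The left-hand side can be computed. Write $X=s\zeta+X'$, where
\[
\zeta=\frac{\varphi_z}{\sqrt{\wt g_O(z,z)}},\qquad s=\sum_x\rho(x)\frac{\wt g_O(x,z)}{\sqrt{\wt g_O(z,z)}},
\]
and $X'$ is centered Gaussian with variance $v-s^2$, independent of $\zeta$. Then
\[
\E[e^{-h\sigma X}]=e^{u(v-s^2)}\,\E[e^{-hs|\zeta|}]=e^{uv}\,\P(|\zeta|>hs).
\]
Hence $\E[1-e^{-u\Delta}]\le\P(|\zeta|\le hs)\le hs$. Finally, $s\le C\E[\rho(\cD)]$ by \eqref{arcsin}, because $\arcsin t\ge t$ and $\wt g_O(x,x)\le g(x,x)\le C$ for $x\in G$.
\end{proof}

To apply this lemma, we must find a critical soup in the perturbed model. Fix $k$ and $\ba$ as in Proposition~\ref{P:contacts} and $x\in G$, and set $r=L_k$, $Q=B(x,r)$ and $\Lambda=B(x,Mr)$. \emph{Until the end of the proof of Lemma~\ref{L:restore}, we condition on the loops in $\cC_1$.} They determine whether $\cN$ occurs, and we assume that it does. Let
\[
U=\{y\in\Lambda;\ d_G(y,A_1)\ge2\},\qquad\rho(v)=1_U(v)\!\!\sum_{y:\,d_G(y,A_1)\le1}\!\!\lambda_{v,y},\qquad\kappa=c_1r^{-\nu}\capa(A_1\cap Q).
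\]
The function $\rho$ is bounded by $C$ and supported on vertices at graph distance $2$ from $A_1$. By \eqref{hit}, $\kappa\le1$, and for $y\in Q\cap U$,
\begin{equation}\label{potential}
\sum_vg_U(y,v)\rho(v)=P_y\big(d_G(Z_{T_U},A_1)\le1\big)\ge P_y(H_{A_1\cap Q}<T_\Lambda)\ge\kappa.
\end{equation}

No cable of $\wt U$ has an endpoint in $A_1$, so $\wt U$ is disjoint from $\cC_1$. Every fundamental loop in $\wt U$ belongs to $\Gamma_0\cup\dots\cup\Gamma_{k+1}$, because $2Mr\le L_{k+1}$. By \eqref{markov} and the assumption on $\ba$, the loops outside $\cC_1$ can therefore be split into two independent Poisson processes $\eta_0$ and $\omega$, where $\eta_0$ has intensity $(\frac12-\delta1_{\Gamma_0})\wt\mu$ restricted to loops in $\wt U$. The set $\cC_2$ is the union of the clusters of $\omega+\eta_0$ which meet $S_2$. A loop which meets $\wt U$ and visits no vertex lies in $\wt U$ and is not fundamental. Consequently,
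\begin{equation}\label{omega}
\text{every loop of $\omega$ which meets $\wt U$ visits a vertex.}
\end{equation}
Let $\eta_1$ be a further independent Poisson process with intensity $\delta\wt\mu$ restricted to the loops of $\Gamma_0$ in $\wt U$. Then $\eta=\eta_0+\eta_1$ is a critical soup in $\wt U$, independent of $\omega$. We write $\mathbf P$ and $\mathbf E$ for the law of $(\omega,\eta_0,\eta_1)$ and its expectation, and set
\[
\widehat A=\{v\in U;\ \text{the cluster of $v$ for $\eta$ meets }\cC_2\}.
\]

\begin{Lem}\label{L:explore}
$\kappa\,\mathbf E[\capa(A_2\cap Q\cap U)]\le Cr^{\nu/2}\,\mathbf E[\rho(\widehat A)]$.
\end{Lem}

\begin{proof}
We may assume that $\kappa>0$. We first cover $A_2\cap U$ by clusters of $\eta$, revealed one at a time. Condition on $\omega$, and let $R$ be the union of its loops. By \eqref{omega}, $R$ meets each cable of $\wt U$ in at most two intervals. Hence
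\[
Y=U\cup(\wt U\cap\partial R)
\]
is finite. We fix an order on $Y$. Almost surely, each point of $Y$ lies in a loop of $\eta_0$.

Suppose that the clusters $\cD_1,\dots,\cD_{i-1}$ of $\eta$ have been revealed, together with the loops of $\eta_0$ and $\eta_1$ which they contain. Consider the configuration formed by $\omega$ and the revealed loops of $\eta_0$, and let $F_i$ be the union of $S_2$ with the clusters of this configuration which meet $S_2$. If some point of $Y\cap\overline{F_i}$ lies outside $\cD_1\cup\dots\cup\cD_{i-1}$, let $z_i$ be the first such point and reveal its cluster $\cD_i$ for $\eta$. Otherwise stop, and set $m=i-1$. Note that $m\le|Y|$. We claim that
\begin{equation}\label{cover}
A_2\cap U\subset(\cD_1\cup\dots\cup\cD_m)\cap G\subset\widehat A.
\end{equation}
Each $z_i$ lies in $\overline{\cC_2}$ and in a loop of $\eta_0$, hence in $\cC_2$. This gives the second inclusion. For the first, it suffices to show that $F=F_{m+1}$ equals $\cC_2$, since $U\subset Y$. Every vertex of $S_2$ lies in a loop of $\omega$ or in a revealed loop of $\eta_0$, so $F$ is open. If $F\ne\cC_2$, there is thus a point $z\in(\cC_2\cap\overline F)\setminus F$. It lies neither in $R$ nor in a revealed loop of $\eta_0$, since otherwise it would belong to $F$. So it lies in a loop of $\eta_0$ whose cluster for $\eta$ has not been revealed. Within this cluster, which is a neighborhood of $z$, the set $F$ is contained in $R$. Therefore $z\in\wt U\cap\partial R\subset Y$. This contradicts the stopping rule, and \eqref{cover} follows.

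Let $O_i=\wt U\setminus(\overline{\cD_1}\cup\dots\cup\overline{\cD_{i-1}})$ and $\Delta_i=\wt g_{O_i}[\rho]-\wt g_{O_{i+1}}[\rho]\ge0$. The event $\{i\le m\}$ and the point $z_i\in O_i$ are determined by $\omega$ and the first $i-1$ steps. Given this information, the unrevealed loops of $\eta$ form a critical soup in the domain $O_i$, by \eqref{markov}. We apply Lemma~\ref{L:shift} at each step. Since $t\mapsto1-e^{-ut}$ is subadditive and the $\cD_i$ are disjoint, \eqref{cover} gives, for all $u>0$,
\begin{equation}\label{summed}
\mathbf E\Big[1-\exp\Big(-u\sum_{i\le m}\Delta_i\Big)\Big]\le C\sqrt u\;\mathbf E\Big[\sum_{i\le m}\rho(\cD_i)\Big]\le C\sqrt u\;\mathbf E[\rho(\widehat A)].
\end{equation}

Now let $K=A_2\cap Q\cap U$. By \eqref{cover}, $O_{m+1}\subset\wt U\setminus K$, and so
\begin{equation}\label{drop}
\sum_{i\le m}\Delta_i\ge g_U[\rho]-g_{U\setminus K}[\rho]\ge\kappa^2\capa(K).
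\end{equation}
To see the second inequality, fix $K\neq\emptyset$ and let $\psi$ be a centered Gaussian field with covariance $g_U$. The middle expression in \eqref{drop} is the variance of the conditional expectation of $X=\sum_v\rho(v)\psi_v$ given $\psi_{|K}$. It is therefore at least $\operatorname{Cov}(X,X')^2/\operatorname{Var}(X')$, where $X'=\sum_ye_K(y)\psi_y$. The covariance is at least $\kappa\capa(K)$ by \eqref{potential}, and $\operatorname{Var}(X')\le g[e_K]=\capa(K)$.

Choose $u=(\kappa^2\capa(Q))^{-1}$. By \eqref{drop} and since $1-e^{-t}\ge t/2$ on $[0,1]$, the left-hand side of \eqref{summed} is at least $\mathbf E[\capa(K)]/(2\capa(Q))$. The lemma follows from \eqref{capball}.
\end{proof}

The set $\widehat A$ is larger than $A_2\cap U$ only because of the loops of $\eta_1$, whose effect we now bound. Let
\[
\cT=\{v\in A_2;\ d_G(v,A_1)\le2\}
\]
be the set of \emph{contacts}, and let $\cW_k^\Lambda$ be the contribution to $\cW_k$ of the paths contained in $\Lambda$.

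\begin{Lem}\label{L:restore}
$\mathbf E[\rho(\widehat A)]\le C\,\mathbf E\big[|\cT\cap\Lambda|+\delta\,\cW_k^\Lambda\big]$.
\end{Lem}

\begin{proof}
Clearly $\rho(\widehat A\cap A_2)\le C|\cT\cap\Lambda|$. Condition on the loops of $\omega+\eta_0$ in $\cC_2$, and let $\eta'$ consist of the loops of $\eta$ which are disjoint from $\cC_2$. By \eqref{markov}, $\eta'$ is dominated by the critical soup in $\wt U\setminus A_2$. It is also independent of the loops of $\eta_1$ which meet $\cC_2$.

Let $v\in\widehat A\setminus A_2$. There is a chain $\gamma_1,\dots,\gamma_n$ of intersecting loops of $\eta$ such that $\gamma_1\in\eta_0$ contains $v$, and $\gamma_n$ is the only one which meets $\cC_2$. A loop of $\eta_0$ which meets $\cC_2$ is contained in it. Hence $n\ge2$ and $\gamma_n\in\eta_1$. By \eqref{obs}, $v$ is connected by loops of $\eta'$ to a vertex $y\in U\setminus A_2$ within graph distance $1$ of a vertex of $\gamma_n$. Since $\gamma_n$ visits at most three vertices and meets $\cC_2$, another use of \eqref{obs} gives $y\in A_2^+$.

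For given $y$, a suitable loop $\gamma_n$ exists with conditional probability at most $C\delta$. The conditional probability that $\eta'$ connects $v$ and $y$ is at most $Cg_{U\setminus A_2}(v,y)$. This follows from \eqref{arcsin}, since $g_{U\setminus A_2}(z,z)\ge1/\lambda_z\ge c$ for $z\in U\setminus A_2$. By independence, the conditional expectation of $\rho(\widehat A\setminus A_2)$ is at most
\[
C\delta\sum_{v\in A_1^+}\sum_{y\in A_2^+}g_{U\setminus A_2}(v,y)\le C\delta\,\cW_k^\Lambda,
\]
because a path in $U\setminus A_2$ avoids $A_1\cup A_2$ and has diameter at most $2ML_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:contacts}]
The set $(A_2\cap Q)\setminus U$ is contained in $\cT\cap\Lambda$, so its capacity is at most $C|\cT\cap\Lambda|$. We combine this with Lemmas~\ref{L:explore} and~\ref{L:restore} and $\kappa\le1$, and integrate over $\cC_1$. This gives
\[
r^{-\nu}\,\E_\ba\big[1_\cN\capa(A_1\cap Q)\capa(A_2\cap Q)\big]\le Cr^{\nu/2}\,\E_\ba\big[1_\cN\big(|\cT\cap\Lambda|+\delta\,\cW_k^\Lambda\big)\big].
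\]
A given vertex or path lies in $\Lambda=B(x,Mr)$ for at most $Cr^D$ centers $x$. Summing over $x$ and dividing by $r^D$, we obtain
\[
\overline\cE_k\le CL_k^{\nu/2}\,\E_\ba\big[1_\cN(|\cT|+\delta\,\cW_k)\big].
\]
On $\cN$, for each $v\in\cT$, the loop rooted at $v$ which follows a geodesic to $A_1$ and returns the same way belongs to $\Gamma_0$. Its $\mu$-mass is at least $c$, by \eqref{p0}. Thus $\E_\ba[1_\cN|\cT|]\le CI_0$, and \eqref{det1} completes the proof.
\end{proof}

\section{Interpolation across scales}\label{S:interp}

We now turn Proposition~\ref{P:contacts} into a comparison between profiles. The event $\{S_1\lr S_2\}$ depends on the fundamental loops only through those which come within graph distance $1$ of the finite set $G\setminus S_2$. These have finite mass, by transience and \eqref{reroot}. Its probability is therefore a smooth function of any finite number of coordinates of $\ba$. On $\cN$, adding a loop creates the connection if and only if the loop meets $\cC_1$ and $\cC_2$. Hence Russo's formula for Poisson processes, see \cite[Chapter 19]{LP}, reads
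\begin{equation}\label{russo}
\frac{\partial}{\partial a_k}\,\Q_\ba(S_1\lr S_2)=I_k,\qquad k\ge0.
\end{equation}

\begin{Lem}\label{L:influence}
There exist $c_2\in(0,\frac12)$ and $C_1$ such that the following holds for all $k\ge1$. If $a_j\ge\frac12$ for $1\le j\le k+2$, and $a_0=\frac12-\delta$ with $0\le\delta\le c_2L_k^{-\nu/2}$, then
\[
I_k\le C_1L_k^{-\nu/2}I_0+\tfrac12I_{k+3}.
\]
\end{Lem}

\begin{proof}
Let $\Sigma=\sum_{j=1}^{k+1}\overline\cE_j<\infty$. Proposition~\ref{P:contacts} applies at each of the scales $1,\dots,k+1$, and summing gives
\[
\Sigma\le CL_k^{\nu/2}\big(I_0+\delta\Sigma+\delta\,\overline\cE_{k+2}\big).
\]
If $c_2$ is small, the middle term can be absorbed in the left-hand side. Moreover, $\overline\cE_{k+2}\le CL_k^\nu I_{k+3}$ by \eqref{det3}. A fundamental loop which meets $\cC_i$ visits $A_i^+$, by \eqref{obs}. Thus \eqref{det2} and \eqref{det1} yield
\[
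I_k\le CL_k^{-\nu}\Sigma\le CL_k^{-\nu/2}I_0+C\delta L_k^{\nu/2}I_{k+3}.
\]
It remains to decrease $c_2$ so that $Cc_2\le1/2$.
\end{proof}

\begin{Prop}\label{P:interp}
There exist $c_3$ and $C_2$ such that, for all $\eps\in(0,c_3]$ and $n\ge1$, some profile $\ba$ satisfies $a_0\ge\frac12-C_2\eps$, $a_k\ge\frac12+\eps$ for $1\le k\le n$, and
\[
\Q_\ba(S_1\lr S_2)\le\wt\P_{1/2}(S_1\lr S_2).
\]
\end{Prop}

\begin{proof}
Let $\mathbf e_j$, $j\ge0$, be the coordinate vectors. For $1\le k\le n$ and $t\in[0,2\eps]$, set
\[
\mathbf v_k=\mathbf e_k-\tfrac12\mathbf e_{k+3}-C_1L_k^{-\nu/2}\mathbf e_0,\qquad\ba^{k,t}=\big(\tfrac12,\tfrac12,\dots\big)+2\eps\sum_{j=k+1}^n\mathbf v_j+t\,\mathbf v_k.
\]
For $j\ge k$, the vector $\mathbf v_j$ has no negative entry at the indices $1,\dots,k+2$. Hence $a^{k,t}_i\ge\frac12$ for $1\le i\le k+2$. Since $\nu>0$,
\begin{equation}\label{budget}
0\le\tfrac12-a_0^{k,t}\le2\eps C_1\sum_{j\ge k}L_j^{-\nu/2}\le C_2\,\eps L_k^{-\nu/2}.
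\end{equation}
Take $c_3=\min(1/8,c_2/C_2)$. Then each $\ba^{k,t}$ is a profile to which Lemma~\ref{L:influence} applies at scale $k$. By \eqref{russo}, the probability of $S_1\lr S_2$ under $\ba^{k,t}$ is non-increasing in $t$. Now $\ba^{n,0}$ is constant equal to $1/2$, and $\ba^{k,2\eps}=\ba^{k-1,0}$ for $k\ge2$. So $\ba=\ba^{1,2\eps}$ satisfies the desired inequality. Each of its coordinates $1,\dots,n$ has been raised by $2\eps$ and lowered by at most $\eps$, and \eqref{budget} gives the bound on $a_0$.
\end{proof}

\section{Denouement}\label{S:end}

It remains to pay for the missing loops of $\Gamma_0$. For this we use the non-fundamental loops, which provide an independent Bernoulli enhancement of the discrete soup, as also observed in \cite{BDKM}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Assume first that $S_1,S_2$ are as in Section~\ref{S:contacts}. Let $\eps\le c_3$ and $n\ge1$, and let $\ba$ be given by Proposition~\ref{P:interp}. Let $\mathcal F$ be the family of connected subsets of $G$ with two or three vertices. Each vertex belongs to at most $C$ of them.

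Under $\Q_\ba$, assign each loop which visits exactly one vertex $x$ to a set $F\in\mathcal F$ containing $x$, uniformly and independently. Call $F$ \emph{glued} if the loops assigned to it cover all cables between its vertices. These events are independent as $F$ varies, and independent of the fundamental loops. Let $x\sim y$, let $z$ be the midpoint of the cable between them, and let $O=\wt{\{x\}}$. The loops which visit $x$ and $z$ but no other vertex have $\wt\mu$-mass
\[
\log\frac{\wt g_O(x,x)}{\wt g_{O\setminus\{z\}}(x,x)}=\log\frac{\lambda_x+\lambda_{x,y}}{\lambda_x}\ge c.
\]
Hence each $F$ is glued with probability at least some $c_4>0$.

The loops of $\Gamma_0\cup\dots\cup\Gamma_n$ under $\P_{1/2+\eps}$ are dominated by the discrete traces of the fundamental loops under $\Q_\ba$, together with an independent Poisson process with intensity $(1+C_2)\eps\mu$ on $\Gamma_0$. The events that this last process has a loop with range $F$ are independent for $F\in\mathcal F$, and have probability at most $C\eps$. Fix $\eps$ so that $C\eps\le c_4$. We can then couple so that all these ranges are glued. It follows that
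\[
\P_{\frac12+\eps}(S_1\lr S_2\text{ by loops of }\Gamma_0\cup\dots\cup\Gamma_n)\le\Q_\ba(S_1\lr S_2)\le\wt\P_{\frac12}(S_1\lr S_2).
\]
A connection uses finitely many loops, so letting $n\to\infty$ proves \eqref{main} in this case.

In general, we may assume that $S_1$ and $S_2$ are disjoint and non-empty, and by monotone convergence that $S_1$ is finite. For finite $V\supset S_1$, apply the above to $S_1$ and $S_2\cup(G\setminus V)$ to get
\[
\P_{\frac12+\eps}(S_1\lr S_2)\le\wt\P_{\frac12}(S_1\lr S_2)+\wt\P_{\frac12}(S_1\lr G\setminus V).
\]
The last term vanishes as $V\uparrow G$, by \eqref{bounded}. This proves \eqref{main}. Taking $S_1=\{x\}$ and $S_2=G\setminus V$ shows in the same way that all clusters are $\P_{1/2+\eps}$-a.s.\ finite.
\end{proof}

To pass to the continuum, we need to know that two large loops in $\Z^3$ which come close to each other are likely to intersect. From now on, distances and balls are Euclidean.

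\begin{Lem}\label{L:near}
Fix $\theta\in(0,1)$. Let $X,X'$ be independent simple random walks on $\Z^3$, each conditioned to end at its starting point, with even lengths $n,n'\in[\theta N^2,N^2/\theta]$. Let $f(t,N)$ be the supremum, over lengths and starting points, of the probability that the distance between their ranges lies in $(0,tN]$. Then
\[
\lim_{t\downarrow0}\limsup_{N\to\infty}f(t,N)=0.
\]
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{T:BLS}]
Let $\alpha=\frac12+\eps$, with $\eps$ from Theorem~\ref{T:main} for $\Z^3$. By \cite[Theorem 1.2]{CDarm}, a positive sign cluster on the cable system of $\Z^3$ joins the box of radius $n\ge1$ to the boundary of the concentric box of radius $n'>n$ with probability at most $C(n/n')^{1/2}$. By symmetry, the isomorphism and \eqref{main}, we get for all large $N$ that
\begin{equation}\label{cross}
\P_\alpha\big(\{|x|<rN\}\lr\{|x|>RN\}\big)\le C(r/R)^{1/2}.
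\end{equation}

Let $\mathcal L^\theta_N$ consist of the random walk loops with root in $B(0,N/\theta)$ and length in $[\theta N^2,N^2/\theta]$, with space divided by $N$ and time by $3N^2$. Let $\mathcal L^\theta$ consist of the Brownian loops with root in $B(0,1/\theta)$ and duration in $[\theta/3,1/(3\theta)]$. Both processes have finite intensity. By the local limit theorem and the invariance principle for bridges, $\mathcal L_N^\theta$ converges in law to $\mathcal L^\theta$. The intensities \eqref{mu} and \eqref{BLS} match, since the parity factor $2$ in the local limit theorem is offset by the restriction to even lengths.

For $t>0$, consider the event that $\{|x|<r\}$ and $\{|x|>R\}$ are joined by a sequence of loops in which consecutive loops are at distance less than $t$. This event is open, and it contains the event that the two sets are connected. If it occurs for $\mathcal L_N^\theta$, then either the event in \eqref{cross} occurs, or two loops of $\mathcal L_N^\theta$ are at a distance in $(0,t)$. The expected number of such pairs is at most $C(\theta)f(t,N)$. By the portmanteau theorem, the two sets are therefore connected in $\mathcal L^\theta$ with probability at most
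\[
C(r/R)^{1/2}+C(\theta)\limsup_{N\to\infty}f(t,N).
\]
Let $t\downarrow0$, using Lemma~\ref{L:near}, and then $\theta\downarrow0$. Since connections are made by finite chains, this proves \eqref{mainBLS}. Letting $R\to\infty$ for each integer $r$ shows that all clusters are a.s.\ bounded.
\end{proof}

We end with some comments.

\begin{Rk}\leavevmode
\begin{enumerate}
\item[1)] The assumption $\nu>0$ makes the costs $L_k^{-\nu/2}$ summable in \eqref{budget}. The half-plane corresponds formally to $\nu=0$, and there the strict inequality fails by \cite{Lu2}. We do not know the exact class of transient graphs on which it holds.
\item[2)] Let $\xi(\alpha)$ be the one-arm exponent of the Brownian loop soup in $\R^3$, see \cite{CDgap,JL}. By \eqref{mainBLS}, $\xi(\frac12+\eps)\ge\frac12$. Gao \cite{Gao} proved that $\xi$ is strictly decreasing where it is positive, and that clusters then have dimension $3-\xi$. Hence their dimension is less than $5/2$ for all $\alpha<\frac12+\eps$. For $\alpha=\frac12$ this is the gap found in \cite{CDgap}.
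\item[3)] The constant $\eps$ is not explicit, and our argument does not decide whether $\alpha_c(\Z^3)$ and $\alpha_c(\R^3)$ coincide.
\end{enumerate}
\end{Rk}

\appendix
\section{Appendix: Proof of Lemma~\ref{L:near}}

The proof is a standard multi-scale hitting argument, in the spirit of \cite{La}. The law of each bridge is invariant under time reversal. Its first three quarters have a bounded density with respect to simple random walk, by the local limit theorem. It therefore suffices to consider independent simple random walks $S,S'$ with $S_0=0$, and to bound the probability of
\begin{equation}\label{nearmiss}
\big\{\dist(S[0,n/2],S'[0,n'/2])\le tN\big\}\cap\big\{S[0,3n/4]\cap S'[0,3n'/4]=\emptyset\big\}.
\end{equation}
Let $t$ be small and then $N$ large. Set $r_j=4^jtN$ and $J=\lfloor\log_4t^{-1/2}\rfloor$, so that $r_{J+1}\le4\sqrt tN$. Choose $Y\subset\Z^3$ with $|Y|\le Ct^{-6}$ such that the balls $B(y,tN)$, $y\in Y$, cover $B(0,N/t)$.

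Suppose that $S$ visits $B(y,r_1)$. For $1\le j\le J$, let $\pi_{y,j}$ be the piece of $S$ between its first exits from $B(y,r_j)$ and from $B(y,2r_j)$ after the first such visit. Given $b\in(0,1)$, call $j$ \emph{good for $y$} if $\capa(\pi_{y,j})\ge br_j$. Conditionally on its past, this piece has fewer than $m=\lceil br_j^2\rceil$ steps with probability at most $Cb$, by Kolmogorov's inequality. By the variational characterization of capacity,
\[
E\big[\capa(S[1,m])^{-1}\big]\le m^{-2}\sum_{i,i'=1}^mE[g(S_i,S_{i'})]\le Cm^{-1/2}.
\]
So $j$ fails to be good with conditional probability at most $C\sqrt b$. The probability that more than $J/2$ indices fail is thus at most $2^J(C\sqrt b)^{J/2}$. We fix $b$ small enough that this is at most $Ct^8$. As $N\to\infty$ and then $t\downarrow0$, the following hold with probability tending to one:
\begin{enumerate}
\item[i)] $S[0,n]\subset B(0,N/t)$;
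\item[ii)] every $y\in Y$ such that $S$ visits $B(y,r_1)$ has at least $J/2$ good indices;
\item[iii)] $S[n/2,3n/4]$ and $S'[n'/2,3n'/4]$ have diameter larger than $2r_{J+1}$.
\end{enumerate}

Condition on a walk $S$ satisfying its part of i)--iii). Let $Y'$ be the set of $y\in Y$ such that $S[0,n/2]$ meets $B(y,r_1)$. By iii), the pieces $\pi_{y,j}$ with $y\in Y'$ are contained in $S[0,3n/4]$. On \eqref{nearmiss}, the walk $S'$ enters some $B(y,r_1)$ with $y\in Y'$ by time $n'/2$. Stop it the first time it enters such a ball, and fix a corresponding $y$. If iii) holds, it must then leave $B(y,r_{J+1})$ without hitting any $\pi_{y,j}$.

The Green function of $B(y,4r_j)$ is at least $c/r_j$ on $B(y,3r_j)$. Hence, for each good $j$, the walk $S'$ started at its exit from $B(y,r_j)$ hits $\pi_{y,j}$ before leaving $B(y,r_{j+1})$ with probability at least $cb$. By the strong Markov property, it avoids all these pieces with probability at most $(1-cb)^{J/2}$. This tends to $0$ with $t$, and all bounds are uniform in the lengths and starting points.\qed

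\end{document}
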